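\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=1.05in]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\Div}{\operatorname{div}}

\title[A Calabi--Yau problem for stable hypersurfaces]{A Calabi--Yau problem for embedded stable minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the properness of complete embedded minimal hypersurfaces in $\R^{n+1}$. For $n=2$, Colding and Minicozzi proved that finite topology implies properness. In higher dimensions, non-proper examples of infinite topology have been obtained by gluing. We prove that from dimension seven on, neither trivial topology nor stability implies properness. For every $n\ge7$ there is a complete embedded stable minimal hypersurface in $\R^{n+1}$, diffeomorphic to $\R^n$ and of bounded curvature, which is not proper. For $n\ge8$ it can be chosen calibrated.

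The examples are steep graphs in the direction of a rotation field. They spiral through the minimal foliation on one side of a Lawson cone and accumulate on one of its leaves. The proof adapts the singular perturbation scheme of D\'avila, del Pino and Wei for translating graphs: a recentered height and a logarithmic correction leave an error that is absorbed by one global Jacobi barrier.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the main result}\label{sec:intro}

An embedded hypersurface $M^n\subset\R^{n+1}$ is complete if its induced metric is complete, and proper if it is a closed subset of $\R^{n+1}$. A proper hypersurface is always complete. The embedded Calabi--Yau problem asks when the converse holds for connected minimal hypersurfaces. It grew out of Calabi's conjecture that a complete minimal hypersurface is unbounded; see \cite{CM} for the history. Embeddedness is essential, since Jorge and Xavier \cite{JX} and Nadirashvili \cite{Nad} found complete non-flat minimal immersions of the disk into a slab and into a ball of $\R^3$.

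For surfaces, each of three natural hypotheses gives a positive answer. The first is finite topology, by the theorem of Colding and Minicozzi \cite{CM}. In particular, a complete embedded minimal disk in $\R^3$ is proper. The second is bounded curvature, by Rosenberg \cite{Ros}. The third is stability, which for a two-sided minimal hypersurface means
\begin{equation}\label{stability}
 \int_M|A|^2\varphi^2\le\int_M|\nabla\varphi|^2
 \qquad\text{for all }\varphi\in C_c^\infty(M).
\end{equation}
Indeed, complete stable minimal surfaces in $\R^3$ are planes \cite{dCP,FCS}.

Less is known in higher dimensions. Aryan and McWeeney \cite{AM} recently constructed complete non-properly embedded minimal hypersurfaces for every $n\ge3$. Their gluing construction uses infinitely many necks, and so leaves open both the case of finite topology and the stable case. For $n\le5$ a complete two-sided stable minimal hypersurface is flat, by work of Chodosh--Li, Chodosh--Li--Minter--Stryker and Mazet \cite{CL,CLMS,Mazet}. For $n=6$ flatness holds under Euclidean volume growth \cite{SS,Bel}. For $n\ge7$ there are non-flat area-minimizing boundaries \cite{BDG,HS}, but these are proper and have Euclidean volume growth. One may therefore ask whether these two properties survive for embedded stable hypersurfaces when flatness does not.

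We show that both fail, even when the three hypotheses above are imposed together.

\begin{theorem}\label{mainthm}
Let $n\ge7$. There is a one-parameter family of complete embedded minimal hypersurfaces $M\subset\R^{n+1}$, no two of them similar, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $M$ is diffeomorphic to $\R^n$, is stable, and has bounded second fundamental form.
\item $M$ is not proper. The set $\overline M\setminus M$ is a smooth non-flat minimal hypersurface.
\item $M$ has infinite volume in a Euclidean ball. Its intrinsic balls of large radius $R$ about a fixed point have volume at least $cR^{n+1}$, with $c>0$.
\end{enumerate}
If $n\ge8$, the hypersurfaces can be chosen so that every compact smooth domain in $M$ has least mass among the integral currents in $\R^{n+1}$ with the same boundary.
\end{theorem}

Thus the Colding--Minicozzi theorem for disks has no analogue in $\R^8$ or in any higher dimension. To our knowledge, no complete non-properly embedded minimal hypersurface of Euclidean space was known that is stable or has finite topology. In the stable class there is no example for $n\le5$, and an example for $n=6$ would contradict the stable Bernstein conjecture. We do not address unstable hypersurfaces of finite topology for $3\le n\le6$.

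The method comes from the recent work of D\'avila, del Pino and Wei \cite{DDW} on non-convex entire translators. Their background is the Bombieri--De Giorgi--Giusti graph, which is modeled on a homogeneous function of degree three with minimal level sets. They use this function as a coordinate, recenter it, remove the slow part of the error by explicit Jacobi modes, including a logarithmic one, and dominate the rest by a single positive barrier. We apply this scheme to graphs in the direction of a rotation. The pitch of a spiral takes the place of the translating speed as the small parameter. Our recentering keeps the hypersurface away from the cone, so the transition layer of \cite{DDW} is not needed, and no result of that paper is used in the proofs.

There are other antecedents. Hypersurfaces that move slowly through the leaves of a Hardt--Simon foliation appear in Simon's construction of prescribed singular sets \cite{Simon}. Minimal disks spiraling into a limit leaf were constructed in a ball of $\R^3$ in \cite{CMlocal}; they are not complete. Complete non-properly embedded minimal planes exist in $\mathbb H^3$ and in $\mathbb H^2\times\R$ \cite{Cos,RT}.

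We now outline the proof. By taking products with Euclidean factors, it suffices to treat $n=k+2$ with $k\in\{5,6\}$. Write the points of $\R^{n+1}=\R^2\times\R^{k+1}$ as $X=(ue^{i\theta},y)$. One side of the Lawson cone $\{|y|=\sqrt k\,u\}$ is foliated by the dilations of a minimal hypersurface
\[
 \Sigma=\{u=U(|y|)\}\cong S^1\times\R^{k+1}.
\]
The universal cover of $\Sigma$ is already a stable non-proper immersion, but all its sheets coincide. The task is to separate them. We look for a hypersurface
\begin{equation}\label{spiral}
 M=\bigl\{\bigl(ue^{iG(u,y)/\kappa},y\bigr):(u,y)\in\Omega\bigr\},
 \qquad \Omega=\{(u,y):u>U(|y|)\},
\end{equation}
where $\kappa>0$ is small. It is minimal exactly when
\begin{equation}\label{equation}
 \cM_\kappa[G]:=\Div\left(\frac{DG}{\sqrt{|DG|^2+\kappa^2u^{-2}}}\right)=0.
\end{equation}
Here $G$ is regarded as a function of $X$ that does not depend on $\theta$. If $G\to-\infty$ on $\partial\Omega$, then $M$ is complete and winds infinitely many times toward $\Sigma$.

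Let $t$ be the homogeneous function whose level sets are the dilations of $\Sigma$, with $t=1$ on $\Sigma$ and with degree chosen so that $t$ vanishes linearly on the cone. In $\R^8$ this degree is three. For $\kappa=0$, every function of $t$ with positive derivative solves \eqref{equation}. We start from $\log(t-1)$, which has the required boundary values. For $\kappa>0$ its error is resonant for the Jacobi operator of the leaves, and this leads to the approximation
\[
 G_0=\log(t-1)+\sigma\log u,
 \qquad \sigma(b-\sigma)=(k+1)\kappa^2,
 \qquad b=\sqrt{k^2-4k-4}.
\]
The number $b$ is the gap between the two radial Jacobi exponents of the cone. For $k\ge1$ it is real exactly when $n\ge7$, which is how the dimension enters. The remaining error decays faster along the leaves, and it is absorbed by ordered barriers $G_0\pm\delta w$.

Section~\ref{sec:cone} constructs the foliation and the function $w$. Section~\ref{sec:coordinates} writes \eqref{equation} in adapted coordinates, and Section~\ref{sec:barriers} proves the barrier inequalities. Section~\ref{sec:existence} produces the solution and proves Theorem~\ref{mainthm}. Appendix~\ref{app} contains the local theory of \eqref{equation}.

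\section{The Lawson cone, its foliation, and Jacobi geometry}\label{sec:cone}

Throughout, $k\in\{5,6\}$, $n=k+2$, and
\[
 \cC=\{|y|=\sqrt k\,u\},\qquad E=\{|y|<\sqrt k\,u\},\qquad
 b=\sqrt{k^2-4k-4},\qquad \mu=\frac{k+2-b}2.
\]
Thus $(b,\mu)=(1,3)$ for $k=5$, and $(b,\mu)=(2\sqrt2,4-\sqrt2)$ for $k=6$. We write $f=O_*(\rho^\alpha)$ if $f^{(j)}(\rho)=O(\rho^{\alpha-j})$ as $\rho\to\infty$ for every $j\ge0$.

\subsection{The profile of the leaves}

The hypersurface $\{u=U(|y|)\}$ is minimal when $U=U(\rho)$ solves
\begin{equation}\label{ODE}
 \frac{U''}{1+(U')^2}+\frac{kU'}\rho=\frac1U.
\end{equation}
The phase-plane analysis of such equations goes back to \cite{BDG}, and the foliation below is classical; see also \cite{HS,Davini}. We give a proof because we need the leading coefficient at infinity to be nonzero, and because for $k=5$ the cone is not area-minimizing.

\begin{lemma}[The profile]\label{profile}
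Equation \eqref{ODE} has a smooth even solution on $\R$ with $U(0)=1$ and
\begin{equation}\label{Usigns}
 0\le U'<\frac1{\sqrt k},\qquad U>\frac\rho{\sqrt k},\qquad U-\rho U'>0
 \qquad\text{for }\rho\ge0.
\end{equation}
For some $c_0>0$ it satisfies
\begin{equation}\label{Uasym}
 U=\frac\rho{\sqrt k}+c_0\rho^{1-\mu}\bigl(1+O_*(\rho^{-1})\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $\xi=\rho^2/(kU^2)$ and $\zeta=kUU'/\rho$, so that $\xi\zeta=\rho U'/U$ and $\xi\zeta^2=k(U')^2$. With a dot denoting $\rho\,d/d\rho$, equation \eqref{ODE} becomes
\begin{equation}\label{system}
 \dot\xi=2\xi(1-\xi\zeta),\qquad
 \dot\zeta=(k+\xi\zeta^2)(1-\zeta)-\zeta(1-\xi\zeta).
\end{equation}
Conversely, a solution of \eqref{system} with $\xi>0$ gives the solution $U=\rho/\sqrt{k\xi}$ of \eqref{ODE}.

The point $(0,k/(k+1))$ is a saddle with eigenvalues $2$ and $-(k+1)$. Its unstable curve is analytic and transverse to $\{\xi=0\}$, and the flow on this curve is analytically linearizable. Hence there is a solution that is analytic in $\rho^2$ near $\rho=0$, with $\xi=\rho^2/k+O(\rho^4)$. The corresponding $U$ is smooth and even, and $U(0)=1$.

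For small $\rho>0$ this orbit lies in
\[
 \mathcal R=\{0<\xi<\zeta^2,\ 0<\zeta<1\}.
\]
On the side $\zeta=1$ we have $\dot\zeta=-(1-\xi)<0$. On the side $\xi=\zeta^2$,
\[
 \rho\frac d{d\rho}\log\frac{\zeta^2}\xi
 =\frac{2(1-\zeta)}\zeta\bigl(k-2\zeta-2\zeta^2-2\zeta^3+\zeta^4\bigr)>0,
\]
because the last factor decreases strictly on $[0,1]$ to the value $k-5\ge0$. Moreover $\xi$ increases in $\mathcal R$, and the corner $(1,1)$ is an equilibrium. The orbit therefore stays in $\mathcal R$ for all $\rho>0$, which gives \eqref{Usigns}. Since $\dot\xi\ge2\xi(1-\xi)$, the orbit converges to $(1,1)$.

The linearization at $(1,1)$ has matrix
\[
 \begin{pmatrix}-2&-2\\1&-k\end{pmatrix},
\]
with eigenvalues $-\mu$ and $-(\mu+b)$. The eigenvector for an eigenvalue $-\lambda$ is $(1,\lambda/2-1)$. The ratio $(\mu+b)/\mu$ is not an integer, so Poincar\'e's theorem gives an analytic linearization. For large $\rho$, the orbit is thus an analytic function of $(a_1\rho^{-\mu},a_2\rho^{-\mu-b})$, with $(a_1,a_2)\ne(0,0)$.

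If $a_1=0$, then $(1-\zeta)/(1-\xi)\to(\mu+b)/2-1\ge1$. But in $\mathcal R$ this quotient is less than $1/(1+\sqrt\xi)$, which tends to $1/2$. Hence $a_1\ne0$. As $\mu,b\ge1$ and $\xi<1$, we get $1-\xi=c\rho^{-\mu}(1+O_*(\rho^{-1}))$ with $c>0$. This proves \eqref{Uasym}.
\end{proof}

\subsection{Geometry of the foliation}

Let $\Sigma=\{u=U(|y|)\}$ and $\Sigma_s=e^s\Sigma$. By Lemma~\ref{profile}, the map $\eta\mapsto\eta/U(|\eta|)$ is a diffeomorphism of $\R^{k+1}$ onto the open ball of radius $\sqrt k$. Therefore
\[
 u=e^sU(\rho),\qquad y=e^s\eta,\qquad \rho=|\eta|,
\]
defines coordinates $(s,\theta,\eta)$ on $E$, and the hypersurfaces $\Sigma_s$ foliate $E$. Their unit normal and support function are
\[
 N=\frac{e_u-U'(\rho)\,\eta/\rho}{W},\qquad
 Z=X\cdot N=e^sz(\rho),
\]
where
\[
 W=\sqrt{1+(U')^2},\qquad z=\frac{U-\rho U'}W>0.
\]
The leaves are minimal and $X\cdot Ds=1$. Hence
\begin{equation}\label{divN}
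 \Div N=0,\qquad Ds=\frac NZ.
\end{equation}

We write $D$ for the Euclidean gradient and $\nabla$ for the gradient along the leaves. The two operators adapted to the foliation are
\[
 T\varphi=Z\,N\cdot D\varphi,\qquad
 L\varphi=Z^{-2}\Div_{\Sigma_s}(Z^2\nabla\varphi).
\]
The first is the normal derivative, normalized by $Ts=1$. The second is the Jacobi operator of a leaf, conjugated by the positive Jacobi field $Z$. For a function $a=a(\rho)$ we have
\begin{equation}\label{radial}
 Ta=-\Bigl(\rho+\frac{zU'}W\Bigr)a',\qquad
 u|\nabla a|=\frac{U|a'|}W,\qquad
 u^2La=\frac{U^2}{mW}\Bigl(\frac{ma'}W\Bigr)',
\end{equation}
where $m=z^2U\rho^k$. Also $D_NN=-\nabla\log Z$, by \eqref{divN}. Consequently every vector field $Y$ tangent to the leaves satisfies
\begin{equation}\label{divtan}
 \Div Y=Z^{-1}\Div_{\Sigma_s}(ZY).
\end{equation}

Let $S^\alpha$ be the space of smooth radial functions of $\eta$ that are $O_*(\rho^\alpha)$, with the seminorms $\sup(1+\rho)^{j-\alpha}|a^{(j)}|$. Note that $U\asymp1+\rho$. By \eqref{radial}, if $a\in S^\alpha$ then
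\begin{equation}\label{calculus}
 Ta\in S^\alpha,\qquad u^2\nabla a\cdot\nabla\log u\in S^\alpha,\qquad
 u^2|\nabla a|^2\in S^{2\alpha}.
\end{equation}

\begin{lemma}[The leaves at infinity]\label{symbols}
The five functions
\[
 \frac Zu,\qquad T\log u,\qquad T\log Z-\mu,\qquad
 |\nabla u|^2-\frac1{k+1},\qquad u^2L\log u-\frac b{k+1}
\]
belong to $S^{-1}$.
\end{lemma}

\begin{proof}
Each function is smooth on $E$ and invariant under dilations and under $O(2)\times O(k+1)$. It is therefore a smooth radial function of $\eta$, and only its behavior at infinity has to be checked. From \eqref{Uasym} and the identity $k+3-2\mu=b+1$, we obtain
\[
 z=c_1\rho^{1-\mu}(1+O_*(\rho^{-1})),\quad
 m=c_2\rho^{b+1}(1+O_*(\rho^{-1})),\quad
 W^2=\frac{k+1}k+O_*(\rho^{-1}),
\]
with $c_1,c_2>0$. The first four assertions now follow from
\[
 \frac Zu=\frac zU,\quad T\log u=\frac z{WU},\quad
 T\log Z=1-\Bigl(\rho+\frac{zU'}W\Bigr)\frac{z'}z,\quad
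 |\nabla u|^2=1-\frac1{W^2}.
\]
For the last one, $L\log u=L\log U$ and $U'/U=\rho^{-1}(1+O_*(\rho^{-1}))$. So \eqref{radial} gives
\[
 u^2L\log u=\frac{bU^2}{W^2\rho^2}(1+O_*(\rho^{-1}))=\frac b{k+1}+O_*(\rho^{-1}).
 \qedhere
\]
\end{proof}

\subsection{A strict Jacobi barrier}

All errors will be measured against the weight
\[
 \omega=U(\rho)^{-1/2}\in(0,1].
\]

\begin{lemma}[Positive barrier]\label{wlemma}
There is a positive function $w\in S^{-1/2}$ with $u^2Lw=-\omega$.
\end{lemma}

\begin{proof}
Define
\[
 I(\rho)=\int_0^\rho mWU^{-5/2},\qquad
 w(\rho)=\int_\rho^\infty\frac{WI}m.
\]
Since $b>1/2$, we have $I=O_*(\rho^{b-1/2})$ and $WI/m=O_*(\rho^{-3/2})$. Thus $w$ is finite, positive and $O_*(\rho^{-1/2})$. Near the origin, $m/\rho^k$ and $I/\rho^{k+1}$ are smooth, even and positive. Hence $w'$ is smooth and odd, and $w$ is a smooth radial function. The equation follows from \eqref{radial}.
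\end{proof}

\section{Adapted coordinates and the approximate solution}\label{sec:coordinates}

The graphs we seek are very steep near $\Sigma$, and the separate terms of \eqref{equation} are then much larger than their sum. The cancellation is due to the minimality of the leaves. We make it explicit before estimating anything.

\subsection{Graphs in the direction of rotation}

Let $\cD=\{s>0\}\subset E$. This is the region obtained by rotating $\Omega$. Its boundary is $\Sigma$, and $u>1$ in $\cD$. We identify functions on $\Omega$ with functions on $\cD$ that do not depend on $\theta$. For such a function $G$, the level sets of the locally defined function $G-\kappa\theta$ have the globally defined unit normal
\begin{equation}\label{nu}
 \nu=\frac{DG-\kappa u^{-1}e_\theta}{\sqrt{|DG|^2+\kappa^2u^{-2}}}.
\end{equation}
The $e_\theta$ component of $\nu$ has zero divergence. Therefore $\Div\nu=\cM_\kappa[G]$, and \eqref{equation} is the minimal surface equation for \eqref{spiral}.

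\subsection{Recentering the height}

The homogeneous height is $t=e^{\mu s}$. We recenter it at $\Sigma$ and set, for $s>0$,
\[
 g(s)=\log(e^{\mu s}-1),\qquad
 q_0(s)=\frac1{g'(s)}=\frac{1-e^{-\mu s}}\mu.
\]
Then
\begin{equation}\label{q0}
 0<q_0<\min\{s,1/2\},\qquad q_0'+\mu q_0=1.
\end{equation}
The last identity will make the leading error the same on all leaves.

\begin{lemma}[Mean curvature in adapted coordinates]\label{exact}
Let $G=g(s)+\psi$, where $\psi$ is smooth, does not depend on $\theta$, and satisfies $|T\psi|\le1$. Put
\[
 q=\frac{q_0}{1+q_0T\psi},\qquad h=Zq,\qquad
 P=|\nabla\psi|^2+\frac{\kappa^2}{u^2},\qquad Q=\sqrt{1+h^2P}.
\]
Then $0<q<1$, and
\begin{equation}\label{exactformula}
 \frac{Q^3}h\cM_\kappa[G]
 =Q^2\bigl(L\psi+\nabla\log q\cdot\nabla\psi\bigr)
 -\frac{Th}ZP-\frac q2\,TP-\frac12\nabla\psi\cdot\nabla(h^2P).
\end{equation}
\end{lemma}

\begin{proof}
The bounds on $q$ follow from \eqref{q0}. Since $TG=1/q$, we have
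\[
 DG=\frac{N+h\nabla\psi}h,\qquad |DG|^2+\frac{\kappa^2}{u^2}=\frac{Q^2}{h^2}.
\]
Using $\Div N=0$, we find
\[
 Q^3\cM_\kappa[G]
 =Q^2\Div(h\nabla\psi)-\frac12(N+h\nabla\psi)\cdot D(h^2P).
\]
By \eqref{divtan}, $\Div(h\nabla\psi)=h(L\psi+\nabla\log q\cdot\nabla\psi)$. Finally,
\[
 \frac12N\cdot D(h^2P)=\frac{T(h^2P)}{2Z}
 =h\Bigl(\frac{Th}ZP+\frac q2\,TP\Bigr).
\]
Dividing by $h$ gives \eqref{exactformula}.
\end{proof}

\subsection{The logarithmic correction}

Far out along a leaf, the leading part of \eqref{exactformula} will be
\begin{equation}\label{model}
 L\psi-|\nabla\psi|^2-\frac{\kappa^2}{u^2}.
\end{equation}
The source $\kappa^2u^{-2}$ decays more slowly than the margin $\omega u^{-2}$ of Lemma~\ref{wlemma}. It must therefore be cancelled, however small $\kappa$ is. By Lemma~\ref{symbols}, the choice $\psi=\sigma\log u$ cancels \eqref{model} to leading order when $\sigma(b-\sigma)=(k+1)\kappa^2$.

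We express all constants in terms of one small parameter $\delta>0$:
\begin{equation}\label{parameters}
 \sigma=\delta^2,\qquad
 \kappa=\Bigl(\frac{\sigma(b-\sigma)}{k+1}\Bigr)^{1/2},\qquad
 \gamma:=\frac{\sigma b}{k+1}=\frac{\sigma^2}{k+1}+\kappa^2.
\end{equation}
Thus $\kappa\asymp\delta$ and $\gamma\asymp\delta^2$. The approximate solution is
\[
 G_0=g(s)+\sigma\log u.
\]

\section{Global barriers}\label{sec:barriers}

The amplitude of the barriers is $\delta$, whereas every error has a factor $\delta^2$. What has to be checked is that every error also carries the weight $\omega$, uniformly as $s\to0$ and as $s\to\infty$.

\begin{proposition}[Ordered barriers]\label{barriers}
For all sufficiently small $\delta>0$, the functions $G^\pm=G_0\pm\delta w$ satisfy
\[
 G^-<G^+,\qquad \cM_\kappa[G^+]<0<\cM_\kappa[G^-]\qquad\text{in }\cD.
\]
\end{proposition}

\begin{proof}
Let $\psi=\sigma\log u\pm\delta w$. In this proof all constants are independent of $\delta$ and of the point of $\cD$. We write $a=O_S(\varepsilon)$ when $a/\varepsilon$ is bounded in $S^{-1/2}$ uniformly in $\delta$. By \eqref{radial}, this implies
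\begin{equation}\label{OS}
 |a|+|Ta|+u|\nabla a|\le C\varepsilon\omega.
\end{equation}

\smallskip
\noindent\emph{1. The derivatives of $\psi$.}
Lemmas~\ref{symbols} and~\ref{wlemma}, together with \eqref{calculus}, give
\begin{equation}\label{psiest}
 T\psi=O_S(\delta),\qquad u|\nabla\psi|\le C\delta,\qquad
 u^2L\psi=\gamma\mp\delta\omega+O_S(\delta^2).
\end{equation}
In particular, Lemma~\ref{exact} applies for small $\delta$. By \eqref{parameters},
\begin{align}
 u^2P&=\kappa^2+\sigma^2|\nabla u|^2
 \pm2\sigma\delta\,u^2\nabla\log u\cdot\nabla w+\delta^2u^2|\nabla w|^2\notag\\
 &=\gamma+O_S(\delta^2).\label{Pest}
\end{align}
Since $T\log u\in S^{-1}$, it follows from \eqref{OS} that
\begin{equation}\label{TPest}
 u^2TP=T(u^2P)-2u^2P\,T\log u=O(\delta^2\omega).
\end{equation}

\smallskip
\noindent\emph{2. The derivatives of $q$.}
We have $q/q_0=1+O(\delta\omega)$. Differentiating $1/q=1/q_0+T\psi$ and using \eqref{OS}, we obtain
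\begin{equation}\label{qest}
 u|\nabla\log q|=qu|\nabla T\psi|=O(\delta\omega),\qquad
 Tq=\frac{q^2}{q_0^2}\,q_0'-q^2T^2\psi=q_0'+O(\delta\omega).
\end{equation}
By Lemma~\ref{symbols} and \eqref{q0},
\begin{equation}\label{Thest}
 \frac{Th}Z=Tq+q\,T\log Z=q_0'+\mu q_0+O(\omega)=1+O(\omega).
\end{equation}

\smallskip
\noindent\emph{3. The denominator.}
Write $h^2P=q^2(Z/u)^2(u^2P)$, and recall that $0<q<1$ and $Z/u\in S^{-1}$. Then \eqref{Pest} and \eqref{qest} give
\begin{equation}\label{Qest}
 Q^2=1+O(\delta^2\omega),\qquad u|\nabla(h^2P)|=O(\delta^2\omega).
\end{equation}

\smallskip
\noindent\emph{4. Conclusion.}
Multiply \eqref{exactformula} by $u^2$. By \eqref{psiest}--\eqref{Qest}, the terms on the right satisfy
\begin{align*}
 u^2Q^2\bigl(L\psi+\nabla\log q\cdot\nabla\psi\bigr)
 &=\gamma\mp\delta\omega+O(\delta^2\omega),\\
 \frac{Th}Z\,u^2P&=\gamma+O(\delta^2\omega),\\
 q\,u^2|TP|+u^2|\nabla\psi\cdot\nabla(h^2P)|&=O(\delta^2\omega).
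\end{align*}
In the second line, the error $O(\omega)$ of \eqref{Thest} is multiplied by $u^2P=O(\delta^2)$. The two constants $\gamma$ cancel, and we are left with
\[
 \frac{u^2Q^3}h\,\cM_\kappa[G^\pm]=\mp\delta\omega+O(\delta^2\omega).
\]
This has the asserted sign for small $\delta$. The ordering follows from $w>0$.
\end{proof}

\section{Existence of complete stable hypersurfaces and non-properness}\label{sec:existence}

\subsection{The solution between the barriers}

By Proposition~\ref{barriers} and Perron's method, in the form of Proposition~\ref{perron}, there is a smooth solution $G$ of \eqref{equation} in $\Omega$ with
\begin{equation}\label{sandwich}
 \bigl|G-g(s)-\sigma\log u\bigr|\le\delta w\le C\delta.
\end{equation}
In particular, $G\to-\infty$ at every point of $\partial\Omega$. Let $M=M_\delta$ be the minimal hypersurface \eqref{spiral}.

\begin{proposition}\label{basic}
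The hypersurface $M$ is embedded, diffeomorphic to $\R^n$, complete and stable. Moreover $\overline M\setminus M=\Sigma$.
\end{proposition}

\begin{proof}
The parametrization $(u,y)\mapsto(ue^{iG/\kappa},y)$ has the smooth left inverse $(x,y)\mapsto(|x|,y)$. It is therefore an embedding of $\Omega\cong\R^n$, and its image is relatively closed in $\cD$.

The induced metric is $du^2+|dy|^2+\kappa^{-2}u^2dG^2$, and $u>1$. Along a curve of finite length, both $(u,y)$ and $G$ thus have finite limits. Since $G\to-\infty$ on $\partial\Omega$, the limit of $(u,y)$ lies in $\Omega$. Hence $M$ is complete.

By \eqref{nu}, the Killing field $\partial_\theta=ue_\theta$ is nowhere tangent to $M$. Its normal component is a Jacobi field without zeros, and this implies \eqref{stability}; see \cite{FCS}.

Finally, fix $y$ and let $u\downarrow U(|y|)$. Then $G/\kappa\to-\infty$, so the angle passes infinitely often through every value modulo $2\pi$. Every point of $\Sigma=\partial\cD$ is therefore a limit point of $M$.
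\end{proof}

\subsection{Curvature estimates}

Although $M$ has infinitely many sheets near $\Sigma$, each sheet is trapped between two nearby leaves and has almost the same area as they do. This allows us to apply Allard's theorem \cite{Allard} to one sheet at a time. We use it in the following form. There are $\varepsilon_A,\beta\in(0,1)$, depending only on $n$, such that a properly embedded minimal hypersurface in $B_r(X)$, passing through $X$ and of area at most $(1+\varepsilon_A)|B_1^n|r^n$, is a single graph in $B_{\beta r}(X)$, with scale-invariant bounds on all derivatives.

\begin{lemma}[Closeness to the leaves]\label{sheets}
Let $X_j\in M_{\delta_j}$, and suppose that $\delta_j\min\{1,s(X_j)\}\to0$. Then $|\nu-N|(X_j)\to0$, and $u|A|(X_j)$ is bounded.
\end{lemma}

\begin{proof}
It is enough to prove both assertions along a subsequence of any given sequence. Write $u_j=u(X_j)$, $s_j=s(X_j)$ and $B^j=B_{u_j/2}(X_j)$. On $B^j$ choose the branch of $\theta$ for which $\kappa\theta=G$ at $X_j$, and set
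\[
 \Gamma_j=\{X\in B^j\cap\cD:G=\kappa\theta\}\subset M_{\delta_j}.
\]
In $B^j$, both $\theta$ and $\log u$ differ by at most $1$ from their values at $X_j$. Define $s_j^\pm>0$ by $g(s_j^\pm)=g(s_j)\pm C_0\delta_j$. If the constant $C_0$ is large, then \eqref{sandwich} gives, in $B^j\cap\cD$,
\begin{equation}\label{trapped}
 G<\kappa\theta\quad\text{where }s\le s_j^-,\qquad
 G>\kappa\theta\quad\text{where }s\ge s_j^+.
\end{equation}
Thus $\Gamma_j$ is properly embedded in $B^j$ and lies between two leaves. Since $ds/dg=q_0$, the bounds \eqref{q0} give
\[
 s_j^+-s_j^-\le C\delta_j\min\{1,s_j\}\longrightarrow0.
\]

Let $B\Subset B^j$ be a ball. Apply the divergence theorem to the divergence-free unit field $\nu$ on $B\cap\{s>s_j^-,\ G<\kappa\theta\}$. Since $\nu$ is the outward normal along $\Gamma_j$, we get
\begin{equation}\label{area}
 \cH^n(\Gamma_j\cap B)\le\cH^n(\Sigma_{s_j^-}\cap B)
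 +\cH^n\bigl(\partial B\cap\{s_j^-\le s\le s_j^+\}\bigr).
\end{equation}

Now dilate by $u_j^{-1}$. Along a subsequence, $X_j/u_j$ converges to a point $X_\infty$ with $u=1$, and $e^{s_j}/u_j\to\lambda\in[0,1]$. Let $\Lambda=\lambda\Sigma$ if $\lambda>0$, and $\Lambda=\cC$ if $\lambda=0$. By Lemma~\ref{profile}, the dilations of $\Sigma_{s_j}$ and $\Sigma_{s_j^\pm}$ all converge to $\Lambda$, smoothly on compact sets away from the origin.

Fix $r<1/4$ so small that the area of $\Lambda$ in $B_r(X_\infty)$ is less than $(1+\varepsilon_A/2)|B_1^n|r^n$. Take $B=B_{ru_j}(X_j)$ in \eqref{area}. After dilation the last term tends to zero, because $\Lambda$ meets every sphere in a set of $\cH^n$ measure zero. Allard's theorem therefore applies to $u_j^{-1}\Gamma_j$ for large $j$. By \eqref{trapped}, these hypersurfaces converge smoothly to $\Lambda$ near $X_\infty$, as single graphs.

This bounds $u|A|(X_j)$, and shows that $\nu(X_j)$ and $N(X_j)$ have the same limit up to sign. The signs agree, since by \eqref{trapped} the normal $\nu$ points to the side of $\Gamma_j$ that contains $\{s\ge s_j^+\}$.
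\end{proof}

Arguing by contradiction with $\delta_j\to0$, we conclude that for all sufficiently small $\delta$,
\begin{equation}\label{curvature}
 |A|\le\frac Cu\le C,\qquad |\nu-N|\le\frac1{10}\qquad\text{on }M_\delta.
\end{equation}
Fix such a $\delta$. The fields $\nu$ and $N$ are equivariant under rotation in $\theta$, and the rotations of $M$ fill $\cD$. Hence the second inequality in \eqref{curvature} holds in all of $\cD$. For the same reason, Lemma~\ref{sheets} with $\delta_j=\delta$ gives
\begin{equation}\label{continuity}
 |\nu-N|\longrightarrow0\qquad\text{as }s\downarrow0.
\end{equation}

\subsection{Volume growth}

By \eqref{Usigns}, $N\cdot e_u=1/W>9/10$. So \eqref{curvature} gives $\nu\cdot e_u\ge1/2$, and from \eqref{nu} we obtain
\[
 G_u>0,\qquad |D_yG|\le2G_u,\qquad \kappa/u\le2G_u.
\]
For fixed $y$, the function $G$ runs from $-\infty$ to $+\infty$ on $(U(|y|),\infty)$. We may therefore solve $G=\kappa\theta$ for $u$, and parametrize $M$ by
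\[
 (y,\theta)\longmapsto(\cU(y,\theta)e^{i\theta},y),\qquad (y,\theta)\in\R^{k+1}\times\R.
\]
The function $\cU$ is smooth, and
\[
 \cU>U(|y|),\qquad |D_y\cU|\le2,\qquad 0<\cU_\theta\le2\cU.
\]
The volume element is at least $\cU\,dy\,d\theta$.

As $\theta\to-\infty$, $\cU$ decreases to $U(|y|)$ locally uniformly. Hence $M\cap B_2(0)$ has infinite volume. Next, the curve $\{y=0,\ -R\le\theta\le0\}$ has length at most $3\,\cU(0,0)R$. For fixed $\theta$, a radial segment from $y=0$ to $|y|=R$ has length at most $3R$. The set $\{|y|\le R,\ -R\le\theta\le0\}$ thus lies in the intrinsic ball of radius $CR$ about the point with parameters $(0,0)$. Its volume is at least
\begin{equation}\label{volume}
 R\int_{|y|\le R}\frac{|y|}{\sqrt k}\,dy=cR^{k+3}=cR^{n+1}.
\end{equation}

\subsection{A calibration in $\R^9$}\label{sec:calibration}

Let $k=6$. We use two classical results. First, the cone $\cC\subset\R^9$ over $S^1\times S^6$ is area-minimizing. This is due to Sim\~oes; see \cite{Lawlor,Davini}. Second, by \cite[Theorem~2.1]{HS}, each side of an area-minimizing hypercone with an isolated singularity is foliated by the dilations of a smooth minimal hypersurface. This hypersurface is transverse to the rays from the origin, and its blow-downs converge smoothly to the cone away from the vertex.

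Let $N'$ be the unit normal of this foliation of $\R^9\setminus\overline E$, pointing toward the cone. Define
\[
 V=\nu\ \text{ in }\cD,\qquad V=N\ \text{ in }E\setminus\cD,\qquad
 V=N'\ \text{ in }\R^9\setminus\overline E.
\]
By \eqref{continuity} and the asymptotics of the two foliations, $V$ extends to a continuous unit field on $\R^9\setminus\{0\}$. It is smooth and divergence-free off $\Sigma\cup\cC$. Continuity across these hypersurfaces and boundedness near the origin imply that $\Div V=0$ in $\R^9$ in the sense of distributions. The mollifications $V_\varepsilon$ are therefore smooth and divergence-free, with $|V_\varepsilon|\le1$.

Let $K\subset M$ be a compact smooth domain, oriented by $\nu$, and let $K'$ be a compactly supported integral current with the same boundary. The flux of $V_\varepsilon$ through $K$ equals its flux through $K'$, which is at most the mass $\mathbf M(K')$. Since $V_\varepsilon\to\nu$ uniformly on $K$, we conclude that $\cH^8(K)\le\mathbf M(K')$.

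\subsection{Proof of Theorem~\ref{mainthm}}

For $n=7$ and $n=8$, assertions (i)--(iii) follow from Proposition~\ref{basic}, the bound \eqref{curvature} and the volume estimates above. For $n=8$ the minimizing property was proved in Section~\ref{sec:calibration}.

For $n>8$, take $M\times\R^{n-8}$ with $M\subset\R^9$. Completeness, embeddedness and properties (ii) and (iii) pass to the product, as do the curvature bound and the Jacobi field without zeros. The field $V$, extended independently of the new variables, calibrates the product.

It remains to distinguish the examples. Consider the normal line at any point of the limit set $\overline M\setminus M$, and let $d$ be the distance along it in the direction $N$. The angle $\theta$ is constant on this half-line. For small $d$, the function $G$ is strictly increasing by \eqref{continuity}, and $G=\log d+O(1)$ by \eqref{sandwich}. Near its base point, the line therefore meets $M$ at distances $d_1>d_2>\cdots$ with
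\[
 \lim_{j\to\infty}\frac{\log d_j}j=-2\pi\kappa.
\]
This limit is invariant under similarities, and $\kappa$ is a strictly increasing function of small $\delta$. Hence different values of $\delta$ give hypersurfaces that are not similar. \qed

\appendix
\section{Local theory for graphs in the direction of rotation}\label{app}

Write $p=(u,y)$ and $\Theta=G/\kappa$. Equation \eqref{equation} takes the form
\begin{equation}\label{killing}
 \Div_p\left(\frac{u^2D\Theta}{\sqrt{1+u^2|D\Theta|^2}}\right)=0.
\end{equation}
It says that the graph $\theta=\Theta(p)$ is minimal in $\{u>0\}\times\R$ with the flat metric $|dp|^2+u^2d\theta^2$. The flux does not depend on $\Theta$ itself, so the weak and strong comparison principles hold for classical sub- and supersolutions. We call a ball $B\Subset\Omega$ \emph{admissible} if its radius is at most $1$.

\subsection{The interior gradient estimate}

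The following estimate is known for general Killing graphs \cite{DLR}. In the flat case it has a short proof by Korevaar's method \cite{Korevaar}.

\begin{lemma}\label{gradient}
Let $\Theta$ solve \eqref{killing} near the closure of an admissible ball $B=B_r(p_0)$. If $\operatorname{osc}_B\Theta\le K$, where $K\ge1$, then $|D\Theta(p_0)|\le C$. The constant depends only on $r$, $K$ and an upper bound for $u$ on $B$.
\end{lemma}

\begin{proof}
On the graph $\Gamma$, the normal component of $\partial_\theta$ is $J=u(1+u^2|D\Theta|^2)^{-1/2}$. It satisfies $\Delta_\Gamma J=-|A|^2J\le0$. Let
\[
 \varphi=1-\frac{|p-p_0|^2}{r^2}-\frac{\theta-\inf_B\Theta}{2K}.
\]
On $\Gamma$ we have $\varphi\le1$, with $\varphi\le0$ over $\partial B$ and $\varphi\ge1/2$ over $p_0$. Since $u>1$, the ambient gradient and Hessian of $\varphi$ are bounded. As $\Gamma$ is minimal, $|\Delta_\Gamma\varphi|\le C$.

For $\ell>0$, the function $(e^{\ell\varphi}-1)/J$ attains a positive maximum $m_0$ at an interior point. There $\Delta_\Gamma e^{\ell\varphi}\le m_0\Delta_\Gamma J\le0$, so that $\ell|\nabla_\Gamma\varphi|^2\le C$. Splitting $\partial_\theta$ into tangential and normal parts, we find at this point
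\[
 \frac1{2K}=|\partial_\theta\varphi|\le u|\nabla_\Gamma\varphi|+CJ.
\]
For a fixed large $\ell$ this gives $J\ge c>0$ there, and hence $m_0\le e^\ell/c$. Thus $J(p_0)\ge ce^{-\ell}(e^{\ell/2}-1)$, which bounds $|D\Theta(p_0)|$.
\end{proof}

By interior elliptic regularity, locally bounded families of solutions are therefore precompact in $C^\infty_{\rm loc}$.

\subsection{Perron's method}

We use the following case of \cite[Theorem~1]{DHL}. In a flat warped product as above, let $B$ be a smooth relatively compact domain of the base whose cylinder $\partial B\times\R$ is mean convex. Then the Dirichlet problem for minimal Killing graphs over $B$ is solvable for all $C^{2,\alpha}$ boundary data.

For an admissible ball of radius $r$, the mean curvature of the cylinder is at least $(n-1)/r-1/u>0$, so this result applies. Continuous boundary data are then handled by uniform approximation, comparison and Lemma~\ref{gradient}.

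\begin{proposition}\label{perron}
Let $G^-\le G^+$ be smooth in $\Omega$, with $\cM_\kappa[G^+]\le0\le\cM_\kappa[G^-]$. Then \eqref{equation} has a smooth solution $G$ in $\Omega$ with $G^-\le G\le G^+$.
\end{proposition}

\begin{proof}
For $\varphi\in C(\Omega)$ and an admissible ball $B$, let $\varphi_B$ be obtained by replacing $\varphi$ in $B$ with the solution that has the same boundary values. Let $\mathcal S$ be the set of continuous functions $\varphi$ such that $G^-\le\varphi\le G^+$ and $\varphi\le\varphi_B$ for every admissible $B$. By comparison, $\mathcal S$ contains $G^-$ and is closed under finite maxima and under $\varphi\mapsto\varphi_B$. Set $G=\sup_{\varphi\in\mathcal S}\varphi$.

Fix an admissible ball $B$ and a point $p\in B$. Choose $\varphi_j\in\mathcal S$ with $\varphi_j(p)\to G(p)$. A subsequence of $(\varphi_j)_B$ converges in $B$ to a solution $H\le G$ with $H(p)=G(p)$.

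Suppose that $H(p')<\varphi(p')$ for some $p'\in B$ and $\varphi\in\mathcal S$. A further subsequence of $(\max\{\varphi_j,\varphi\})_B$ then converges to a solution $H'$ with $H\le H'\le G$ and $H'(p')>H(p')$. Since $H'(p)=H(p)$, this contradicts the strong comparison principle. Hence $G=H$ in $B$, and $G$ is a smooth solution.
\end{proof}

\end{document}
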